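# Grothendieck's étale reconstruction conjecture over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grothendieck conjectured that schemes of finite type over a finitely generated field, and the morphisms between them, can be recovered from their étale topoi. This is known when the base field is infinite. We settle the remaining case of a finite base field. On each irreducible component, a morphism of topoi over the base that preserves closed points is a morphism of schemes composed with a profinite power of Frobenius. In particular, the étale topos over the base determines the perfection of the scheme. The proof combines the Creutz–Voloch dictionary between homomorphisms of fundamental groups and adelic points with a new rigidity theorem for curves in their Jacobians. It also removes two hypotheses from the Hom-theorem of Saïdi and Tamagawa, and it determines the Brauer–Manin set of every curve of genus at least 2 over a global function field.

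## 1. Introduction

### 1.1. The problem and previous results

Let $X$ and $Y$ be schemes of finite type over a field $k$. Write $a_X\colon X_{\mathrm{et}}\to(\operatorname{Spec}k)_{\mathrm{et}}$ for the structure morphism of the étale topos. A *$k$-morphism* $X_{\mathrm{et}}\to Y_{\mathrm{et}}$ is a geometric morphism $u$ together with an isomorphism $\alpha\colon a_Yu\cong a_X$. It is *pinned* if the induced continuous map $X\to Y$ sends closed points to closed points.

Grothendieck's conjecture [Gr], as formulated and extended to positive characteristic in [CHW], concerns finitely generated $k$. It predicts that the pinned $k$-morphisms are exactly the morphisms of schemes, once universal homeomorphisms are inverted.

Voevodsky [Vo] proved this for normal $X$ in characteristic 0. Carlson, Haine and Wolf [CHW] proved it for all $X$ and $Y$ over every **infinite** finitely generated field. Berens [Be] independently treated infinite fields of positive characteristic, and Carlson and Stix [CS] treated sub-$p$-adic fields. The proof in [CHW] needs a nontrivial discrete valuation on $k$, so it does not apply to finite fields.

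Over finite fields, the main reconstruction theorems concern *isomorphisms*: of function fields [Uc], of hyperbolic curves [Tam, Mo], and of curves inside their Jacobians [Zi]. For homomorphisms, Saïdi and Tamagawa [ST, Theorem B] proved that an open homomorphism between absolute Galois groups of global function fields is geometric under three conditions:

* it maps decomposition groups onto open subgroups of decomposition groups;
* the induced map on places has finite fibres;
* it is "inertia-rigid", a compatibility between its actions on the inertia groups at different places.

They left open whether the third condition is automatic. A morphism of topoi does not evidently satisfy it.

### 1.2. Results

From now on $k=\mathbb F_q$ has characteristic $p$. Let $\mathrm{Fr}\in G_k=\operatorname{Gal}(\bar k/k)$ be the Frobenius element. Let $F$ be the $q$-power Frobenius endomorphism of a $k$-scheme; it acts on $\bar k$-points as $\mathrm{Fr}$. For a morphism $f$ and $\gamma\in G_k$, write $\gamma f$ for the map $x\mapsto\gamma(f(x))$ on $\bar k$-points.

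Call a map $X(\bar k)\to Y(\bar k)$ *twisted regular* if its restriction to each reduced irreducible component $X_i$ is $\gamma_if_i$, for some $\gamma_i\in G_k$ and some $k$-morphism $f_i\colon X_i\to Y$. A pinned $k$-morphism $u$ induces a map $\bar u\colon X(\bar k)\to Y(\bar k)$ (see §4).

**Theorem A.** *Let $X$ and $Y$ be schemes of finite type over a finite field $k$.*

1. *Pinned $k$-morphisms $X_{\mathrm{et}}\to Y_{\mathrm{et}}$ have no nontrivial automorphisms. The map $u\mapsto\bar u$ is a bijection from their isomorphism classes to the twisted regular maps $X(\bar k)\to Y(\bar k)$.*
2. *If $X$ is irreducible, then $f\mapsto f_{\mathrm{et}}$ induces a bijection*
$$\operatorname{Hom}_k(X^{\mathrm{perf}},Y^{\mathrm{perf}})/F^{\mathbb Z}\ \xrightarrow{\ \sim\ }\ \{\text{pinned geometric morphisms }u\text{ such that }a_Yu\cong a_X\}/\cong.$$
3. *The topoi $X_{\mathrm{et}}$ and $Y_{\mathrm{et}}$ are equivalent over $k$ if and only if $X^{\mathrm{perf}}\cong Y^{\mathrm{perf}}$ over $k$.*

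The twists cannot be avoided. Since $G_k$ is abelian, each $\gamma\in G_k$ is an automorphism of $a_X$. Changing $\alpha$ by it gives a $k$-morphism $\gamma\cdot u$ which induces $\gamma\bar u$ on points. So the literal full faithfulness statement of [CHW] fails over a finite field, and Theorem A shows that these twists account for the whole failure.

The main step is an anabelian theorem. Let $K$ and $L$ be function fields in one variable over $k$, possibly with larger constant fields. Let $K^{\mathrm a}$ be an algebraic closure of $K$. Call a Galois extension $\tilde L/L$ *admissible* if:

* it contains $\bar k$ and a finite subextension of genus at least 2;
* for each finite subextension $L'$, it contains the maximal unramified abelian prime-to-$p$ extension of $L'\bar k$.

For example, $\operatorname{Gal}(\tilde L/L)$ can be $G_L$ or the fundamental group of any hyperbolic curve.

**Theorem B.** *Let $\tilde L/L$ be admissible, and let $\phi\colon G_K\to\operatorname{Gal}(\tilde L/L)$ be a continuous homomorphism over $G_k$. Suppose that, for all but finitely many places $v$ of $K$, it maps a decomposition group above $v$ into a decomposition group above some place $w(v)$ of $L$. Suppose also that $\phi$ is open, or that $v\mapsto w(v)$ has finite fibres.*

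*Then there is a $k$-embedding $\iota\colon\tilde L\to K^{\mathrm a}$ with $g\circ\iota=\iota\circ\phi(g)$ for all $g\in G_K$. It is unique up to integral powers of $z\mapsto z^q$.*

**Corollary C.** *Let $K$ and $L$ be any global function fields. An open homomorphism $G_K\to G_L$ comes from a field embedding if and only if it maps decomposition groups onto open subgroups of decomposition groups.*

Thus the second and third conditions of Saïdi and Tamagawa follow from the first. We do not prove that the first holds for every open homomorphism.

The method also has a Diophantine consequence.

**Theorem D.** *Let $X$ be a smooth projective geometrically connected curve of genus at least 2 over a global function field $K$. Then $X(\mathbb A_K)^{\mathrm{Br}}=\overline{X(K)}$.*

This was known for nonisotrivial curves [PV, CV3]. For a constant curve $C$ over $k(D)$, it was known when $g(D)<g(C)$ [CV1], and its étale descent version was known when $J_C$ is not an isogeny factor of $J_D$ [CV2].

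### 1.3. Method

We start from the key idea of Creutz and Voloch [CV2]; see also [CV1, §5]. A homomorphism $\pi_1(D)\to\pi_1(C)$ that respects decomposition groups amounts to an unobstructed adelic point of $C$ over $k(D)$. By Tate's theorem, this gives an element of $\operatorname{Mor}(D,J_C)\otimes\hat{\mathbb Z}$ which sends $D(\bar k)$ into $C$.

The new step, in §2, shows that such an element is a morphism up to Frobenius. On $D(\mathbb F_{q^n})$ it agrees with a morphism to $J_C$ of degree $O(q^n)$, which is slightly too large for a zero count. The pigeonhole principle yields three Frobenius twists whose *differences* have degree at most $\varepsilon q^n$, and this suffices.

To pass from curves to arbitrary schemes we use Kummer classes, as in [Vo, CHW].

**Notation.** Let $k_n=\mathbb F_{q^n}$ and $\hat{\mathbb Z}'=\prod_{\ell\ne p}\mathbb Z_\ell$. Let $T'A=\prod_{\ell\neq p}T_\ell A$ for an abelian variety $A$. The cyclotomic character $\chi\colon G_k\to\hat{\mathbb Z}'^\times$ is injective.

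**Lemma 1.1.** *If $a\chi(\gamma)=b$ with $a,b\in\mathbb Z$ and $a\neq0$, then $\gamma\in\mathrm{Fr}^{\mathbb Z}$.*

*Proof.* The number $b/a$ is a unit at every $\ell\ne p$, so it is $\pm p^i$. Hence a positive power of $\gamma$ lies in $\mathrm{Fr}^{\mathbb Z}$. Now use that $\hat{\mathbb Z}/\mathbb Z$ is torsion-free. ∎

## 2. Rigidity of curves in their Jacobians

Let $C$ and $D$ be smooth projective geometrically connected curves over $k$, with $g(C)\ge2$. Using divisors of degree one, fix Abel–Jacobi maps $C\subset J$ and $j\colon D\to J_D$ over $k$. Put
$$H=\operatorname{Hom}_k(J_D,J),\qquad \Lambda=\operatorname{Mor}_k(D,J)=J(k)\oplus H,\qquad \hat\Lambda=\Lambda\otimes\hat{\mathbb Z}.$$
For $\lambda\in\hat\Lambda$, write $\lambda=c+\lambda^0\circ j$ with $c\in J(k)$ and $\lambda^0\in H\otimes\hat{\mathbb Z}$. Since $J(\bar k)$ is torsion, $\lambda$ and $\lambda^0$ define Galois-equivariant maps on $\bar k$-points. On $D(k_n)$, the map $\lambda$ agrees with any $g\in\Lambda$ congruent to it modulo $|J(k_n)|$. For a morphism $f\colon D\to C$ we write $f_*=f^0$.

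Let $\mathcal L$ be a symmetric ample line bundle on $J$. For $g\in\Lambda$, the integer $\|g\|^2=\deg g^*\mathcal L$ depends only on $g^0$. It defines a positive definite quadratic form on $H_{\mathbb R}$. Since $F^*\mathcal L\cong\mathcal L^q$, we have $\|Fg\|=q^{1/2}\|g\|$.

Define
$$s\colon C^3\to J^2,\qquad s(z_0,z_1,z_2)=(z_1-z_0,\ z_2-z_0).$$
Let $\Omega\subset J^2$ be the open set of pairs $(t_1,t_2)$ for which $0,t_1,t_2$ are distinct.

**Lemma 2.1.**

1. *For $0\neq t\in J(\bar k)$, the set $C\cap(C+t)$ has at most two points. In particular, a nonconstant morphism $f$ to $C$ is determined by $f_*$.*
2. *The map $s^{-1}(\Omega)\to\Omega$ is a closed immersion.*
3. *(de Franchis) There is a finite set $\mathcal M$ of nonconstant morphisms $D_{\bar k}\to C_{\bar k}$ such that every nonconstant morphism is $F^bf$ with $b\ge0$ and $f\in\mathcal M$.*

*Proof.* (1) Suppose $t=[P-Q]=[P'-Q']$ with $P\ne P'$. Then $P+Q'$ and $P'+Q$ are distinct and linearly equivalent. So $C$ is hyperelliptic and $P'$ is the conjugate of $Q$. This determines $P'$.

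(2) The map is proper, and its source consists of triples of distinct points. Two such triples with the same image differ by a translation, which is zero by (1).

A nonzero vector in the kernel of $ds$ would force the tangent lines of $C$ at $z_0,z_1,z_2$ to coincide in $\operatorname{Lie}J$. This is impossible, because the fibres of the canonical map have at most two points. A proper unramified morphism that is injective on $\bar k$-points is a closed immersion.

(3) After removing powers of $F$, the inseparable degree is less than $q$. The separable degree is bounded by Riemann–Hurwitz. So $f_*$ lies in a bounded subset of the lattice $\operatorname{Hom}_{\bar k}(J_D,J)$, and (1) applies. ∎

The next proposition is the heart of the paper.

**Proposition 2.2.** *For every $\eta>0$ there is an integer $M$ with the following property. Let $n\geq1$, $g\in\Lambda$ and $\Sigma\subset D(k_n)$. Suppose that*
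$$|\Sigma|\ge\eta q^n\qquad\text{and}\qquad g(\Sigma)\subset C(\bar k)\smallsetminus C(k_M).$$
*Then some $k$-morphism $f\colon D\to C$ agrees with $g$ on $\Sigma$.*

*Proof.* Replace $\mathcal L$ by a power so that $W=s(C^3)$ is the common zero locus of some sections of $\mathcal L\boxtimes\mathcal L$. Choose $\varepsilon>0$ with $8\varepsilon^2<\eta$. Cover the compact torus $H_{\mathbb R}/H$ by $N$ sets of diameter less than $\varepsilon$, and put $M=(2N)!$.

The operator $F^n-1$ is invertible on $H_{\mathbb R}$. Put $\theta=(F^n-1)^{-1}g^0$. Three of the points $F^a\theta$, for $0\le a\le2N$, lie in the same set of the cover. So there are distinct $a_0,a_1,a_2\in[0,2N]$ and elements $h_1,h_2\in H$ with
$$\|(F^{a_i}-F^{a_0})\theta-h_i\|<\varepsilon\qquad(i=1,2).$$
Define
$$\delta_i=(F^{a_i}-F^{a_0})\,g-(F^n-1)\,h_i\circ j\in\Lambda,\qquad \delta=(\delta_1,\delta_2)\colon D\to J^2.$$
Then $\delta_i^0=(F^n-1)\big((F^{a_i}-F^{a_0})\theta-h_i\big)$, so $\|\delta_i\|\le(q^{n/2}+1)\varepsilon\le2\varepsilon q^{n/2}$. Therefore
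$$\deg\delta^*(\mathcal L\boxtimes\mathcal L)\le8\varepsilon^2q^n<|\Sigma|.\tag{2.1}$$

Since $F^n-1$ kills $J(k_n)$, for $x\in\Sigma$ we have
$$\delta(x)=s\big(F^{a_0}g(x),\,F^{a_1}g(x),\,F^{a_2}g(x)\big).$$
These three points are distinct because $g(x)\notin C(k_M)$. Thus $\delta(\Sigma)\subset W\cap\Omega$. By (2.1), every section of $\mathcal L\boxtimes\mathcal L$ that vanishes on $W$ pulls back to zero on $D$. Hence $\delta(D)\subset W$.

By Lemma 2.1(2), $\delta$ lifts to $C^3$ on the open set $\delta^{-1}(\Omega)$, which contains $\Sigma$. The lift extends to $D$. Its first coordinate $f_0$ agrees with $F^{a_0}g$ on $\Sigma$. Take $f=F^{a_0(n-1)}f_0$. ∎

**Lemma 2.3.** *Fix $m$. For $m\mid n$ and $\mu\in\hat\Lambda$, every fibre of $\mu$ on $D(k_n)$ has at most*
$$q^n/|\mu^0(J_D(k_m))|+O(q^{n/2})$$
*points. The implied constant depends only on $D$ and $m$.*

*Proof.* The trace $\operatorname{Tr}$ from $k_n$-points to $k_m$-points commutes with $\mu^0$. So on a fibre of $\mu$, the element $\operatorname{Tr}j(x)$ stays in one coset of the kernel of $\mu^0$ on $J_D(k_m)$.

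This element is the Frobenius of $x$ in the $J_D(k_m)$-cover of $D_{k_m}$ pulled back from the Lang isogeny $F^m-1$. That cover is geometrically connected. By the Weil bounds, each element of $J_D(k_m)$ occurs $q^n/|J_D(k_m)|+O(q^{n/2})$ times. ∎

**Proposition 2.4.** *Let $n_1\mid n_2\mid\cdots$ be unbounded, and put $k_\infty=\bigcup k_{n_i}$. Let $\lambda\in\hat\Lambda$. Suppose that $\lambda^0(J_D(k_\infty))$ is infinite and that*
$$\limsup_i\ q^{-n_i}\,\#\{x\in D(k_{n_i}):\lambda(x)\in C\}>0.$$
*Then there are a nonconstant $k$-morphism $f\colon D\to C$ and $\gamma\in G_k$ such that $(\lambda^0-\gamma f_*)(J_D(k_\infty))$ is finite.*

*Proof.* Pass to a subsequence along which the displayed ratio is at least $2\eta>0$. Take $M$ from Proposition 2.2. By Lemma 2.3, applied with arbitrarily large $m$ from the sequence, only $o(q^{n_i})$ points of $D(k_{n_i})$ map into the finite set $C(k_M)$.

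For large $i$, Proposition 2.2 therefore gives a $k$-morphism $f_i\colon D\to C$ that agrees with $\lambda$ on at least $\eta q^{n_i}$ points of $D(k_{n_i})$. It is nonconstant, since it takes values outside $C(k)$.

By Lemma 2.1(3) and compactness, we may assume that $f_i=F^{b_i}f$ with $f$ fixed, and that $\mathrm{Fr}^{b_i}\to\gamma$. The morphism $f$ is defined over $k$, because $f_i$ is and $F$ is injective on points.

Fix a term $m$ of the sequence. For large $i$ we have $(\lambda-f_i)^0=\lambda^0-\gamma f_*$ on $J_D(k_m)$. Apply Lemma 2.3 to the zero fibre of $\lambda-f_i$ and let $i\to\infty$. This gives
$$|(\lambda^0-\gamma f_*)(J_D(k_m))|\le1/\eta.$$
The bound is independent of $m$. ∎

**Theorem 2.5 (Rigidity).** *Let $\lambda\in\hat\Lambda$.*

1. *If $\lambda(D(\bar k))\subset C(\bar k)$, then $\lambda=\gamma f$ on $D(\bar k)$ for some $k$-morphism $f\colon D\to C$ and some $\gamma\in G_k$.*
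2. *Suppose that $\lambda(x)\in C(k_n)+J(k_n)[p^\infty]$ for all $n$ and all $x\in D(k_n)$ outside a fixed finite set. Suppose also that $\lambda^0\ne0$ on $T'J_D$. Then $\lambda^0=\gamma f_*$ on $T'J_D$ for some nonconstant $f\colon D_{\bar k}\to C_{\bar k}$ and some $\gamma\in G_k$.*

Together with [CV1, Theorem 5.1], part (1) answers [CV1, Question 1.4].

*Proof.* We use repeatedly that a finite quotient of a divisible group is trivial.

(1) If $\lambda^0$ kills $J_D(\bar k)$, then $\lambda$ is a constant in $C(k)$. Otherwise apply Proposition 2.4 with $n_i=i!$. It gives $\lambda^0=\gamma f_*$ on $J_D(\bar k)$, so $\lambda=\gamma f+t$ for a constant $t$. Since $\gamma f$ is surjective onto $C(\bar k)$, we have $C+t\subset C$. Thus $t=0$.

(2) Let $S$ be a finite set of primes different from $p$, containing some $\ell$ with $\lambda^0\neq0$ on $T_\ell J_D$. Choose $m$ such that all points of $J[p](\bar k)$, and of $J_D[\ell]$ for $\ell\in S$, are rational over $k_m$. Put $n_i=m\prod_{\ell\in S}\ell^i$.

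The group $G_{k_m}$ acts on $J[p^\infty](\bar k)$ through a pro-$p$ group. For $\ell\in S$, it acts on $J_D[\ell^\infty]$ through a pro-$\ell$ group. Hence
$$J(k_\infty)[p^\infty]=J(k_m)[p^\infty],\qquad J_D[\ell^\infty]\subset J_D(k_\infty)\quad(\ell\in S).\tag{2.2}$$
By the pigeonhole principle, there is $t\in J(k_m)[p^\infty]$ such that $\lambda-t$ satisfies the hypotheses of Proposition 2.4 over $k_m$.

It follows that the set of $(\gamma,f)\in G_k\times\mathcal M$ with $\lambda^0=\gamma f_*$ on $T_\ell J_D$ for all $\ell\in S$ is nonempty. These sets are closed in a compact space and decrease as $S$ grows. So they have a common point. ∎

## 3. Homomorphisms of Galois groups

For a function field $E$ in one variable over $\bar k$, let $T(E)$ be the Galois group of its maximal unramified abelian prime-to-$p$ extension. It is the module $T'$ of the Jacobian.

Let $\iota\colon E_1\to E_2^{\mathrm{perf}}$ be a $k$-embedding, not necessarily $\bar k$-linear. Extend it to algebraic closures. The rule $g\mapsto\iota^{-1}g\iota$ induces a map $\iota^\sharp\colon T(E_2)\to T(E_1)$, independent of the extension. Composing $\iota$ with $z\mapsto z^q$ does not change $\iota^\sharp$.

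Suppose $E_1=\bar k(C)$, with $C$ defined over a finite extension $k'$ of $k$. Then $G_{k'}$ acts on $E_1=k'(C)\otimes_{k'}\bar k$. For $\gamma\in G_{k'}$ and a nonconstant $\bar k$-morphism $f$ from the curve of $E_2$ to $C$, we have
$$(f^*\circ\gamma^{-1})^\sharp=\gamma f_*.\tag{3.1}$$

**Lemma 3.1.** *If $E_1$ has genus at least 2 and $\iota_1^\sharp=\iota_2^\sharp$, then $\iota_1$ and $\iota_2$ differ by an integral power of $z\mapsto z^q$. If they also agree on $\bar k$, they are equal.*

*Proof.* After composing with powers of $z\mapsto z^q$, we may assume that each $\iota_i$ has image in $E_2$ and fixes $k'$. Then $\iota_i=f_i^*\circ\gamma_i^{-1}$ as in (3.1). So $f_{1*}=\gamma f_{2*}$, where $\gamma=\gamma_1^{-1}\gamma_2$.

Compose each side with its adjoint for the Weil pairings. Since $f_{i*}f_i^*=\deg f_i$, we obtain $\deg f_1=\chi(\gamma)\deg f_2$.

By Lemma 1.1 over $k'$, we have $\gamma=\mathrm{Fr}_{k'}^b$, and by symmetry we may take $b\ge0$. Lemma 2.1(1) gives $f_1=F_{k'}^bf_2$. Finally, $F_{k'}^*\circ\mathrm{Fr}_{k'}$ is the map $z\mapsto z^{|k'|}$ on $E_1$. So $\iota_1(z)=\iota_2(z)^{|k'|^b}$.

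The last assertion holds because no nonzero power of $z\mapsto z^q$ is trivial on $\bar k$. ∎

**Proof of Theorem B.** Consider pairs of finite Galois extensions $K'/K$ and $L'/L$, with $L'\subset\tilde L$, such that:

* $L'$ has genus at least 2, and $\phi(G_{K'})\subset\operatorname{Gal}(\tilde L/L')$;
* $K'$ and $L'$ have the same constant field $k'$;
* their curves $D$ and $C$ have $k'$-points $x_0$ and $y_0$.

The last two conditions can be arranged by extending constants. So these pairs form a directed system, and the fields $L'$ exhaust $\tilde L$. Fix one pair, and use $x_0,y_0$ for the Abel–Jacobi maps.

*Step 1: a profinite morphism to the Jacobian.* The homomorphism $G_{K'\bar k}\to T'J$ induced by $\phi$ kills every inertia group. Indeed, the image in $T_\ell J$ of inertia at a place of norm $Q$ is a quotient of $\mathbb Z_\ell(1)$. Frobenius at that place acts on it by $Q$, whereas its eigenvalues on $T_\ell J$ have absolute value $Q^{1/2}$.

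So $\phi$ induces a $G_{k'}$-equivariant map $\phi'\colon T'J_D\to T'J$, and a homomorphism
$$T'J_D\rtimes G_{k'}\longrightarrow T'J\rtimes G_{k'},\tag{3.2}$$
where the splittings come from $x_0$ and $y_0$. Tate's theorem [Tat] states that
$$\operatorname{Hom}_{k'}(J_D,J)\otimes\mathbb Z_\ell=\operatorname{Hom}_{G_{k'}}(T_\ell J_D,T_\ell J).$$
Hence $\phi'$ is induced by some $\lambda^0\in\operatorname{Hom}_{k'}(J_D,J)\otimes\hat{\mathbb Z}$, whose $p$-component we take to be zero.

Let $k''/k'$ be finite. By Kummer theory and Lang's theorem, the sections of $T'J\rtimes G_{k'}$ over $G_{k''}$, up to $T'J$-conjugacy, form the group
$$H^1(k'',T'J)=J(k'')/J(k'')[p^\infty].$$
The section of a point $y\in C(k'')$ has class $[y-y_0]$. The same holds for $D$. The map (3.2) acts on classes by $z\mapsto c+\lambda^0(z)$, where $c\in J(k')$ represents the image of the section of $x_0$. Put $\lambda=c+\lambda^0\circ j$.

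Let $x\in D(k'')$ lie above a nonexceptional place $v$. By hypothesis, (3.2) sends its section to the section of a point $y\in C(k'')$ above $w(v)$. Therefore
$$\lambda(x)-y\in J(k'')[p^\infty].\tag{3.3}$$

*Step 2: $\phi'\ne0$.* If $\phi$ is open, then $\phi'$ has open image. Suppose instead that $v\mapsto w(v)$ has finite fibres and that $\phi'=0$. As in (2.2), choose an infinite algebraic extension $k_\infty/k'$ with $J(k_\infty)[p^\infty]$ finite. By (3.3), the infinitely many nonexceptional $x\in D(k_\infty)$ give only finitely many $y$. This is a contradiction.

*Step 3: an equivariant embedding.* Theorem 2.5(2) over $k'$ and (3.1) give an embedding $\iota'\colon L'\bar k\to K'\bar k$ with $\iota'^\sharp=\phi'$.

For $g\in G_K$, the embedding $g\circ\iota'\circ\phi(g)^{-1}$ induces the map
$$h\longmapsto\phi(g)\,\phi'(g^{-1}hg)\,\phi(g)^{-1}=\phi'(h).$$
It agrees with $\iota'$ on $\bar k$, because $\phi$ lies over the abelian group $G_k$. By Lemma 3.1 it equals $\iota'$.

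*Step 4: passage to the limit.* Let $\iota''$ be the embedding attached to a larger pair $(K'',L'')$. Both $\iota'$ and $\iota''|_{L'\bar k}$ induce the map $T(K''\bar k)\to T(L'\bar k)$ given by $\phi$. By Lemma 3.1 they differ by a power of Frobenius.

Normalize the embeddings for all larger pairs, by powers of Frobenius, to agree with $\iota'$ on $\bar k$. By Lemma 3.1 they are then compatible, and their union is the required $\iota$.

Any equivariant embedding induces $\phi'$ at every level. So uniqueness also follows from Lemma 3.1. ∎

**Proof of Corollary C.** Necessity is clear. For sufficiency, let $\phi$ map a decomposition group $D_v$ onto an open subgroup $D'$ of a decomposition group.

For the Galois group $G$ of a local field of positive characteristic, $\operatorname{Hom}(G,\mathbb Z/\ell)$ is infinite exactly when $\ell$ is the characteristic. So $K$ and $L$ have the same characteristic $p$.

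The tame quotient $\hat{\mathbb Z}'(1)\rtimes\hat{\mathbb Z}$ of $D'$ has no nontrivial normal pro-$p$ subgroup, since $\hat{\mathbb Z}$ acts faithfully. Hence $\phi$ induces a surjection of tame quotients, and so of their commutator subgroups. These subgroups are open in $\hat{\mathbb Z}'(1)$, and conjugation acts on them by the cyclotomic characters.

Thus $\phi$ preserves the cyclotomic character on each $D_v$, and on $G_K$ by Chebotarev's theorem. So $\phi$ lies over $G_{\mathbb F_p}$. Apply Theorem B with $k=\mathbb F_p$. ∎

## 4. Morphisms of topoi are twisted regular

### 4.1. Points

We need three formal facts about a pinned $k$-morphism $u\colon X_{\mathrm{et}}\to Y_{\mathrm{et}}$.

**(T1)** The points of $X_{\mathrm{et}}$ over closed points of $X$ are the stalk functors at $x\in X(\bar k)$. The isomorphisms from $x$ to $x'$ are the elements of $G_k$ carrying $x$ to $x'$ [SGA4, VIII.7.9]. These stalk functors form a conservative family.

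Hence for $x\in X(\bar k)$ there is a unique pair consisting of a point $\bar u(x)\in Y(\bar k)$ and a natural isomorphism
$$(u^*\mathcal F)_x\cong\mathcal F_{\bar u(x)}$$
compatible with $\alpha$. The map $\bar u$ and these isomorphisms are $G_k$-equivariant and compatible with composition.

**(T2)** Let $V\to Y$ and $W\to X$ be étale of finite type, and let $\sigma\in(u^*V)(W)$. Localization gives a pinned $k$-morphism $u_\sigma\colon W_{\mathrm{et}}\to V_{\mathrm{et}}$. The point $\bar u_\sigma(w)\in V(\bar k)$ is the germ of $\sigma$ at $w$, read through (T1). In particular, we may restrict $u$ to open subschemes. We may also extend the base field to $k_n$ without changing $\bar u$.

**(T3)** By extension of the base field, $\bar u$ is continuous for the Zariski topologies of $X_{\bar k}$ and $Y_{\bar k}$. If its image is finite, it is therefore locally constant and equivariant, so it is induced by a $k$-morphism. If $X$ is irreducible and $\bar u$ has infinite image, then it has infinite image on every nonempty open set.

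A *topos function* on $X$ is a map $X(\bar k)\to\bar k$ of the form $\bar u$ with $Y=\mathbb A^1$. Topos functions can be pulled back along morphisms of schemes.

### 4.2. Kummer classes

Let $X$ be smooth, affine and integral. Put $\Gamma_X=\mathcal O(X)^\times$, written additively, and $\hat\Gamma_X=\Gamma_X\otimes\hat{\mathbb Z}'$.

Choose a normal projective compactification $\bar X$, with boundary divisors $Z_1,\dots,Z_r$. The map $(\operatorname{ord}_{Z_i})_i\colon\Gamma_X\to\mathbb Z^r$ has finite kernel of order prime to $p$. So $\Gamma_X$ is finitely generated and embeds in $\hat\Gamma_X$.

Every discrete valuation $v$ of $k(X)$ gives a map $\operatorname{ord}_v\colon\hat\Gamma_X\to\hat{\mathbb Z}'$. Every $\xi\in\hat\Gamma_X$ defines a function $X(\bar k)\to\bar k^\times$. For $f\in\Gamma_X$, the element $\chi(\gamma)f$ defines the function $\gamma f$.

**Lemma 4.1.** *An element of $\hat\Gamma_X$ is determined by its function. Every nowhere vanishing topos function $\psi$ is the function of an element $[\psi]\in\hat\Gamma_X$.*

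*Proof.* Suppose $\xi$ defines the function 1. Let $N$ be prime to $p$, and let $g\in\Gamma_X$ represent $\xi$ modulo $N$. Then $g$ is an $N$-th power in the residue field of every closed point. By Chebotarev's theorem, $g$ becomes an $N$-th power after adjoining $\mu_N$ to the constants. So $N$ divides every $\operatorname{ord}_{Z_i}g$.

Thus $\operatorname{ord}_{Z_i}\xi=0$ for all $i$, and $\xi$ is a torsion element of $\Gamma_X$. Its function is 1, so it is trivial.

The group $\operatorname{Pic}X$ is finitely generated, since $X$ is regular and of finite type over $\mathbb Z$ (see [Ka]). The Kummer sequence therefore gives $\hat\Gamma_X=\varprojlim_{p\nmid N}H^1(X,\mu_N)$. Restriction to $x\in X(k_n)$ is evaluation in $\varprojlim H^1(k_n,\mu_N)=k_n^\times$.

Write $\psi=\bar u$ with $u\colon X_{\mathrm{et}}\to(\mathbb G_m)_{\mathrm{et}}$. The isomorphism $\alpha$ identifies $u^*\mu_N$ with $\mu_N$. Let $[\psi]$ be the class of the pullbacks of the Kummer torsors of $\mathbb G_m$. By (T1), its value at $x$ is $\psi(x)$. ∎

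**Lemma 4.2.** *Let $X$ be integral, and let $f,f'\colon X\to Y$ be $k$-morphisms with infinite image. If $f'=\gamma f$ on $X(\bar k)$, then $\gamma\in\mathrm{Fr}^{\mathbb Z}$.*

*Proof.* Shrink $X$ and compose with a suitable function on an affine open subset of $Y$. We may then assume that $X$ is smooth and affine and that $f,f'$ are nonconstant units. By Lemma 4.1, $f'=\chi(\gamma)f$ in $\hat\Gamma_X$. Take the order at a zero of $f$ on $\bar X$ and apply Lemma 1.1. ∎

### 4.3. One function

**Proposition 4.3.** *Let $\psi$ be a topos function on an integral scheme $X$. On some dense open set we have $\psi=\gamma f$, with $f$ a regular function and $\gamma\in G_k$.*

*Proof.* By (T3) we may assume that $\psi$ has infinite image. Shrink $X$ so that it is smooth and affine and $\psi$ avoids 0 and 1.

*Curves.* Suppose $\dim X=1$. Put $K=k(X)$ and $U=\mathbb A^1\smallsetminus\{0,1\}$, with coordinate $t$. The morphism $X_{\mathrm{et}}\to U_{\mathrm{et}}$ induces a homomorphism
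$$\phi\colon G_K\to\pi_1(X)\to\pi_1(U)$$
over $G_k$. By (T1), it maps the decomposition group of each closed point of $X$ into that of its image. The fibres of the map on closed points are proper closed subsets of $X$, so they are finite.

Theorem B gives an equivariant embedding $\iota$. The element $\iota(t)$ is fixed by $G_K$. After composing $\iota$ with Frobenius, we may assume that $f=\iota(t)$ lies in $K$. Shrink $X$ so that $f$ is a unit.

Up to a factor in $\chi(G_k)$ coming from the choice of base points, $[\psi]$ is represented by the cocycles
$$g\longmapsto\frac{\phi(g)\,t^{1/N}}{t^{1/N}}=\iota^{-1}\!\left(\frac{g\,f^{1/N}}{f^{1/N}}\right).$$
On roots of unity, $\iota^{-1}$ acts as an element of $G_k$. Hence $[\psi]=\chi(\gamma)f$ for some $\gamma$, and $\psi=\gamma f$.

*Higher dimension.* For each $i$, choose a closed point $P_i\in Z_i$ on no other boundary divisor. Choose an integral curve in $\bar X$ that meets $X$ and contains every $P_i$. Let $T$ be any smooth affine dense open subset of its intersection with $X$.

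If $g\in\Gamma_X$ is not torsion, then $g$ or its inverse is regular and zero at some $P_i$, by normality. So $g|_T$ is not torsion. Thus the restriction map $\operatorname{res}\colon\Gamma_X\to\Gamma_T$ has finite kernel. There is then a homomorphism $\rho\colon\Gamma_T\to\Gamma_X$ with $\rho\circ\operatorname{res}=N$ for some $N\geq1$.

The class $[\psi]$ is not torsion, so neither is its restriction. By Lemma 4.1, $\psi|_T$ has infinite image. By the curve case, after shrinking $T$ there is $\gamma$ such that $\xi=\chi(\gamma)^{-1}[\psi]$ restricts to an element of $\Gamma_T$. Applying $\rho$ for this $T$ gives $N\xi\in\Gamma_X$.

The quotient $\hat\Gamma_X/\Gamma_X$ is a sum of copies of $\hat{\mathbb Z}'/\mathbb Z$, whose torsion is $p$-primary. So $f=q^b\xi$ lies in $\Gamma_X$ for some $b$. Then $\psi=\gamma\,\mathrm{Fr}^{-b}f$. ∎

**Lemma 4.4.** *Let $\psi$ be a topos function on a smooth curve $T$, and let $f\colon T\to\mathbb P^1$ be a $k$-morphism. If they agree outside a finite set, they agree everywhere.*

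*Proof.* Suppose $\psi(x)\ne f(x)$. After extending $k$ and passing to a component, we may assume that $x$ is rational and $T$ is geometrically integral. By continuity (T3), $f$ is nonconstant.

Choose a nonzero rational function $h$ on $\mathbb P^1$ that is a unit at $\psi(x)$ and vanishes at $f(x)$. Then $h\circ\psi$ is a nowhere vanishing topos function near $x$, so $\operatorname{ord}_x[h\circ\psi]=0$.

On a smaller open set, Lemma 4.1 gives $[h\circ\psi]=h\circ f$. But $\operatorname{ord}_x(h\circ f)$ is a positive integer, a contradiction. ∎

### 4.4. Arbitrary targets

**Proposition 4.5.** *Let $X$ be integral, and let $u\colon X_{\mathrm{et}}\to Y_{\mathrm{et}}$ be a pinned $k$-morphism. Then $\bar u=\gamma f$ for some $k$-morphism $f\colon X\to Y$ and some $\gamma\in G_k$.*

*Proof.* By (T3) we may assume that $\bar u$ has infinite image. Suppose first that $Y$ is closed in $\mathbb A^m$.

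*Step 1: the coordinates have a common twist.* Let $\psi_1,\psi_2$ be coordinates of $\bar u$ with infinite image. By Proposition 4.3, $\psi_i=\gamma_if_i$ on a dense open set.

We choose irreducible polynomials $P_1,P_2\in k[t]$ and prime divisors $v_1,v_2$ on a normal projective model of $X$ such that
$$\operatorname{ord}_{v_i}P_i(f_i)>0,\qquad \operatorname{ord}_{v_1}P_2(f_2)=\operatorname{ord}_{v_2}P_1(f_1)=0.$$
This is possible because, as $P$ runs over the monic irreducible polynomials, the functions $P(f_i)$ have nonempty and pairwise disjoint sets of zero divisors. First choose $P_1$ and $v_1$ so that $v_1$ is not a pole of $f_2$. Then all but finitely many $P_2$ work.

The product $P_1(\psi_1)P_2(\psi_2)$ is the composite of $\bar u$ with a regular function on $Y$. So it is a topos function, and it equals some $\gamma_3f_3$ generically. On a small open set, Lemma 4.1 gives
$$\chi(\gamma_1)\,[P_1(f_1)]+\chi(\gamma_2)\,[P_2(f_2)]=\chi(\gamma_3)\,[f_3].$$
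Apply $\operatorname{ord}_{v_1}$, $\operatorname{ord}_{v_2}$ and Lemma 1.1. We get $\gamma_1\equiv\gamma_3\equiv\gamma_2$ modulo $\mathrm{Fr}^{\mathbb Z}$.

Coordinates with finite image are regular by (T3), and they remain so after twisting. Replacing $u$ by a twist, we may therefore assume that $\bar u$ is a morphism on a dense open set $X_0$.

*Step 2: extension to $X$.* Let $Z\subset X\times(\mathbb P^1)^m$ be the closure of the graph over $X_0$. Every $\bar k$-point of $Z$ lies in the image of a smooth integral curve $T\to Z$ that meets this graph. Apply Lemma 4.4 to each coordinate on $T$. It shows that the point has the form $(x,\bar u(x))$.

So $Z\subset X\times Y$, and the proper surjection $Z\to X$ is bijective on $\bar k$-points. It is thus a finite universal homeomorphism, and some power $F^b$ of the Frobenius of $X$ factors through it. Hence $\mathrm{Fr}^b\bar u$ is a morphism on all of $X$.

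*Step 3: general $Y$.* Cover $Y$ by finitely many affine open sets. On each nonempty preimage we have $\bar u=\gamma_if_i$. By Lemma 4.2, the $\gamma_i$ agree modulo $\mathrm{Fr}^{\mathbb Z}$. Composing the $f_i$ with powers of $F$ makes the $\gamma_i$ equal. The $f_i$ then agree on the $\bar k$-points of the overlaps, and they glue because $X$ is reduced. ∎

## 5. Proof of Theorem A

**Part (1).** By Proposition 4.5, applied to each component, $\bar u$ is twisted regular.

By (T1), an isomorphism $u\cong u'$ over $k$ forces $\bar u=\bar u'$, and it induces the identity on each stalk $\mathcal F_{\bar u(x)}$. So there is at most one such isomorphism.

*Injectivity.* Suppose $\bar u=\bar u'$. Let $V\to Y$ be étale with $V$ affine. By (T2), both $u^*V$ and $u'^*V$ are subsheaves of the sheaf
$$W\longmapsto\operatorname{Maps}(W(\bar k),V(\bar k)).$$
We show that these subsheaves are equal.

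Let $\sigma\in(u^*V)(W)$ and $w\in W(\bar k)$. After replacing $W$ by a connected étale neighbourhood of $w$, (T1) gives $\sigma'\in(u'^*V)(W)$ with $\bar u_\sigma(w)=\bar u'_{\sigma'}(w)$. We claim that these two maps are equal. Since $W$ is connected, it suffices to show that they agree on a reduced irreducible component $W_0$ whenever they agree at one of its points.

By Proposition 4.5, they have the forms $\gamma f$ and $\gamma'f'$ on $W_0$. Their composites to $Y$ agree, and $V\to Y$ is quasi-finite. If their images are finite, we can take $\gamma=\gamma'=1$. Otherwise Lemma 4.2, applied to the composites, lets us take $\gamma=\gamma'$.

Now $f$ and $f'$ lift the same morphism through the separated étale map $V\to Y$, and they agree at a point. Hence $f=f'$, which proves the claim.

By symmetry $u^*V=u'^*V$, naturally in $V$. Every sheaf on $Y$ is canonically a colimit of such $V$. So we obtain an isomorphism $u^*\cong u'^*$. It is the identity on stalks, and therefore it is an isomorphism over $k$.

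*Surjectivity.* Let $\psi$ be twisted regular, equal to $\gamma_if_i$ on $X_i$. Put $u_i=\gamma_i\cdot(f_i)_{\mathrm{et}}$. On $X_i\cap X_j$, the morphisms $u_i$ and $u_j$ induce the same map on points. By what we have proved, they are uniquely isomorphic over $k$. Uniqueness gives the cocycle condition.

Étale sheaves satisfy effective descent along the finite surjection $\coprod X_i\to X$ [SGA4, VIII.9.4]. So the functors $u_i^*$ glue to a functor $u^*$, and their structure isomorphisms glue too. This functor preserves colimits and finite limits, as can be checked on each $X_i$. It defines a pinned $k$-morphism with $\bar u=\psi$.

**Part (2).** Surjectivity follows from (1), since twisting does not change the underlying geometric morphism.

For injectivity, suppose $f_{\mathrm{et}}\cong f'_{\mathrm{et}}$ as geometric morphisms. After composing with powers of $F$, we may assume that $f$ and $f'$ come from morphisms $X\to Y$. As $X$ is connected and $G_k$ is abelian, $\operatorname{Aut}(a_X)=G_k$. So $f'=\gamma f$ on points for some $\gamma$.

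If the image is infinite, then $\gamma\in\mathrm{Fr}^{\mathbb Z}$ by Lemma 4.2. If it is finite, $\gamma$ acts on it as a power of $\mathrm{Fr}$. In both cases $f'=F^bf$ on $X^{\mathrm{perf}}$ for some $b\in\mathbb Z$.

**Part (3).** One direction is the topological invariance of the étale topos [SGA4, VIII.1.1].

Conversely, an equivalence $u$ over $k$ induces a homeomorphism. So it is pinned, and it matches the components $X_i$ of $X$ with the components $Y_i$ of $Y$. Write $\bar u=\gamma_if_i$ on $X_i$, with $f_i\colon X_i^{\mathrm{perf}}\to Y_i^{\mathrm{perf}}$. Applying (2) to $u$ and its inverse on these components shows that $f_i$ is an isomorphism.

Choose $n$ such that, whenever $X_i\cap X_j$ is finite, all its geometric points are rational over $k_n$. Choose one representative in $G_{k_n}$ for each class in $G_k/\mathrm{Fr}^{\mathbb Z}$ that occurs. Absorbing powers of $F$ into the $f_i$, we may assume that the $\gamma_i$ are these representatives.

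If $X_i\cap X_j$ is infinite, Lemma 4.2 gives $\gamma_i=\gamma_j$. If it is finite, both elements act trivially on its image. So the $f_i$ agree on the points of all intersections, and so do their inverses.

In a perfect ring, a sum of radical ideals is radical. Hence the scheme-theoretic intersections of unions of these components are reduced, and the morphisms glue. We obtain mutually inverse morphisms between $X^{\mathrm{perf}}$ and $Y^{\mathrm{perf}}$. ∎

## 6. Proof of Theorem D

The inclusion $\overline{X(K)}\subset X(\mathbb A_K)^{\mathrm{Br}}$ is standard. For nonisotrivial $X$, the equality is [CV3, Theorem 1.1].

Suppose $X=C\times_kK$ with $K=k(D)$. By [CV1, Theorem 1.1],
$$X(\mathbb A_K)^{\mathrm{Br}}=C(K)\cup C^{\mathrm{MW}}.$$
Here $C^{\mathrm{MW}}$ is the intersection of $\prod_vC(k(v))$ with the closure of $J(K)$ in $\prod_vJ(k(v))$. It is viewed inside $X(\mathbb A_K)$ through the inclusions $k(v)\subset K_v$.

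That closure is the image of $\hat\Lambda$. By Theorem 2.5(1), each element of $C^{\mathrm{MW}}$ is $\gamma f$ for some $f\in C(K)$ and $\gamma\in G_k$. It is the adelic limit of the rational points $F^{b_i}f$ whenever $b_i\to\infty$ and $\mathrm{Fr}^{b_i}\to\gamma$. This proves the constant case.

The reduction of the isotrivial case to the constant case is due to [CPV, Theorem 1.7]. Here is a direct argument. Choose a finite Galois extension $K'/K$, with constant field $k'$, such that $X_{K'}\cong C\times_{k'}K'$. Write $F$ for the $k'$-Frobenius.

Isomorphism schemes between curves of genus at least 2 are finite. So the descent datum of $X$ is given by semilinear automorphisms of $C$ itself. Hence the action of $\operatorname{Gal}(K'/K)$ on $X(K')$ commutes with $F$.

Let $P\in X(\mathbb A_K)^{\mathrm{Br}}$. By corestriction, $P\in X(\mathbb A_{K'})^{\mathrm{Br}}$, and $P$ is Galois-invariant. If $P\in X(K')$, then $P\in X(K)$.

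Otherwise $P=\lim F^{b_i}f$ as above, with $f\in X(K')$. For $\tau\in\operatorname{Gal}(K'/K)$ we also have $P=\lim F^{b_i}(\tau f)$. Reducing at all places gives $\gamma f=\gamma(\tau f)$ on geometric points, so $f=\tau f$. Thus every $F^{b_i}f$ lies in $X(K)$, and $P\in\overline{X(K)}$. ∎
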